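\documentclass{amsart}
\usepackage{amssymb}

\theoremstyle{remark}
\newtheorem{rem}{Remark}[subsection]
\newtheorem{example}[rem]{Example}
\theoremstyle{definition}
\newtheorem{defn}[rem]{Definition}
\theoremstyle{plain}
\newtheorem{lemma}[rem]{Lemma}
\newtheorem{cor}[rem]{Corollary}
\newtheorem{thm}[rem]{Theorem}

\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\NS}{NS}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\Rec}{Rec}
\DeclareMathOperator{\Lev}{Lev}
\DeclareMathOperator{\Nil}{Nil}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\dlog}{dlog}
\newcommand{\M}{\mathcal{M}}
\newcommand{\calL}{\mathcal{L}}
\newcommand{\relPic}{\underline{\Pic}}
\newcommand{\relHom}{\underline{\Hom}}
\newcommand{\Gm}{\mathbb{G}_m}
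\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\Gt}{\widetilde{G}}
\newcommand{\Tt}{\widetilde{T}}
\renewcommand{\O}{\mathcal{O}}
\newcommand{\Oh}{\widehat{\O}}
\newcommand{\longto}{\longrightarrow}

\begin{document}

\title[Line bundles on moduli stacks of torsors]{Line bundles on moduli stacks of torsors:\\ arbitrary curves and reductive group schemes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $C \to S$ be a flat projective family of curves, possibly with non-reduced fibres. Let $G$ be a smooth affine group scheme over $C$ with reductive identity component and finite component group. We classify the line bundles on the moduli stack of $G$--torsors, in terms of reciprocity laws on $C$ and of torsors under a finite extension of a torus. On a smooth curve this extends the exact sequence of Biswas and Hoffmann to all reductive group schemes. On a non-reduced curve the Picard functor can have a formal part, which we compute for simply connected $G$ in characteristic zero.
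\end{abstract}

\maketitle

\section{Introduction}
The Picard group of the stack $\M_G$ of principal $G$--bundles on a smooth projective curve $C$ over an algebraically closed field $k$ was determined in stages. For simply connected almost simple $G$ it is infinite cyclic, by Laszlo and Sorger \cite{LS, So} over $\mathbb C$ and by Faltings \cite{Fa} in general. Complex semisimple groups were treated in \cite{BLS, La, Te}. Biswas and Hoffmann \cite{BH} then settled the case of a connected reductive group $G$ over $k$. They proved that each component $\M_G^d$ has only constant functions, that its Picard functor is representable, and that there is an exact sequence
\begin{equation} \label{BHseq}
 0 \longto \relHom(\pi_1(G), J_C) \longto \relPic(\M_G^d) \longto \NS(\M_G^d) \longto 0
\end{equation}
with an explicit lattice on the right.

Later work relaxes some of their hypotheses. Fringuelli and Viviani \cite{FV1, FV2} study constant connected groups on families of smooth curves. Belkale and Fakhruddin \cite[\S 7]{BF} compute the Picard group for a simply connected simple group on a singular complex curve. Heinloth \cite{He} and Damiolini, Hong and Gao \cite{DH} study non-constant simply connected groups on a smooth curve. These papers do not describe the Picard functor on a non-reduced curve, or for a general reductive group scheme, or for a disconnected group.

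Here we allow all of this at once, in any characteristic. The curve is any flat projective family $C \to S$ with fibres of dimension at most one. The group $G$ is any smooth affine group scheme over $C$ such that $G^0$ is reductive and $G/G^0$ is finite.

The central charge of a line bundle is then no longer an integer. Its place is taken by a \emph{level}. This is a system of characters of $K_2$ of the ring of rational functions, one for each point of the curve, which are trivial on the local rings, satisfy a product formula, and vary algebraically (Definition \ref{def:rec}). For semisimple simply connected $G$ we prove
\begin{equation} \label{introA}
 \relPic(\M_G) \cong \Lev_{C'},
\end{equation}
where $C' \to C$ is the finite \'etale cover that parametrises the simple factors of $G$. There is one proviso, concerning symplectic factors on generically non-reduced fibres in characteristic $2$. It disappears if $K_2$ is replaced by the Schur multiplier of $G$ (Theorems \ref{thm:sc} and \ref{thm:K2}).

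If $C$ is a curve over $k$ with $r$ one-dimensional irreducible components, then $\Lev_C$ is the product of $\Z^r$ and an infinitesimal part. It is representable if and only if that part vanishes. In characteristic zero the infinitesimal part is a formal vector group of dimension
\[
 \dim \coker\big(d: H^1(C, \O_C) \to H^1(C, \Omega^1_C)\big) - r
\]
(Theorems \ref{thm:lev} and \ref{thm:char0}). On a plane double line, for instance, $\relPic(\M_{\SL_n}) \cong \Z \times \widehat{\mathbb G}_a^2$ for $n \geq 2$. So the representability statement of \cite{BH} fails on general curves.

Our main result, Theorem \ref{mainthm}, treats all $G$. It identifies line bundles on $\M_G$ with pairs consisting of a level and a line bundle on $\M_N$, with an equivariance prescribed by the level. Here $N$ is an extension of $G/G^0$ by a maximal torus. On a smooth curve over $k$ we make this explicit. Each component then has only constant functions and a representable Picard functor. For every reductive group scheme, split or not, we get an exact sequence like \eqref{BHseq} in which Prym varieties replace the Jacobian. For constant $G$ it is \eqref{BHseq}.

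We give no closed formula for the infinitesimal levels in positive characteristic. We also do not know whether the proviso in \eqref{introA} is necessary. For disconnected groups, and for groups that are not simply connected on singular curves, the classification is in terms of line bundles on $\M_N$ rather than by a list of generators.

Several ideas in the proof are borrowed. The central extension attached to a line bundle on the affine Grassmannian is used as in \cite{LS, Fa, BH}. The link between central extensions of adelic groups and reciprocity laws goes back to Moore \cite{Mo} and Matsumoto \cite{Ma}. On smooth curves, extensions by $K_2$ are related to loop groups and line bundles in \cite{BD, TZ}. The formula in characteristic zero is a global form of the results of Bloch \cite{Bl} and Kassel \cite{Ka}. The final descent follows \cite{La, BH}. Unlike \cite{BH}, we cannot start from Faltings' theorem, since a non-reduced curve may have no smooth point. We use instead only that points of the Grassmannian can be joined by chains of projective lines.

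Section \ref{sec:prelim} contains the facts about torsors that we need. Section \ref{sec:sc} treats simply connected groups, and Section \ref{sec:lev} computes the levels on a curve over a field. The main theorem is proved in Section \ref{sec:red}.

\section{Torsors on a family of curves} \label{sec:prelim}
This section fixes the notation. It also shows that a reductive group scheme over a curve becomes quasi-split after an \'etale base change.

\subsection{Conventions}
The base $S$ is a noetherian scheme with infinite residue fields. (For an arbitrary noetherian base, our results apply to its strict henselisations.) A \emph{test scheme} is a noetherian $S$--scheme $S'$. An \emph{Artinian point} of $S'$ is a morphism $\Spec A \to S'$, where $A$ is Artinian local with algebraically closed residue field. Artinian points lift to \'etale covers. If $S'$ is affine, then $\O(S')$ embeds into a finite product of such rings $A$, by primary decomposition. In particular, functions are determined by their values at Artinian points.

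A \emph{curve} is a flat projective morphism $C \to S$ with fibres of dimension at most one. A \emph{divisor} on $C_{S'}$ is a relative effective Cartier divisor; it is finite over $S'$. For a smooth affine group scheme $G$ over $C$, the stack $\M_G$ of $G$--torsors is algebraic and locally of finite type over $S$ \cite{HR}. It is smooth, since coherent $H^2$ vanishes on curves. As in \cite{BH}, we put $\relPic(\M)(S') = \Pic(\M \times_S S')/\Pic(S')$.

Let $A$ be a strictly henselian noetherian local ring over $S$. A divisor on $C_A$ is a disjoint union of divisors with one closed point each. For a finite set $\Sigma$ of closed points of $C_A$, put
\[
 \O_\Sigma := \varinjlim_{D \cap \Sigma = \emptyset} \Gamma(C_A \setminus D, \O), \qquad \O_x := \O_{\{x\}}, \qquad K := \O_\emptyset,
\]
where $D$ runs over divisors. By prime avoidance, $\O_\Sigma$ is the semilocal ring of $C_A$ at $\Sigma$ and at the associated points of the closed fibre. It is a subring of $K$. Data of finite presentation over a strict henselisation of $S'$ will be spread out to an \'etale neighbourhood without further comment.

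Now let $A$ be an Artinian point, and let $x$ be a closed point that is not associated. We write $\Oh_x$ for the complete local ring at $x$, and $K_x$ for its total ring of fractions. The ring $K_x$ is Artinian, and $K$ has dense image in it. We call $x$ \emph{general} if moreover $(C_A)_{\mathrm{red}}$ is smooth at $x$. A \emph{parameter} at a general point $x$ is an element of $\O_x \cap K^*$ that restricts to a uniformiser of $(C_A)_{\mathrm{red}}$.

\begin{lemma} \label{generic}
Suppose that $S = \Spec A_0$ is Artinian local with algebraically closed residue field, and let $\Xi$ be a finite set of closed points of $C$. Let $A$ be an Artinian point of $S$, let $x \in C_A$ be closed, and let $u_1, \ldots, u_n \in K^*$. Then there are a smooth connected $A_0$--scheme $W$, a point $w_0 \in W(A)$, disjoint divisors $D, D'$ on $C_W$, and units $U_i$ on $C_W \setminus (D \cup D')$, such that:
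\begin{itemize}
\item[i)] $U_i(w_0) = u_i$, the support of $D_{w_0}$ lies in $\{x\}$, and $x \notin D'_{w_0}$.
\item[ii)] For all $A_0$--points $w$ of a dense open subset of $W$, each $y \in D_w$ is general and not in $\Xi$. One of the $U_i(w)$ is $t^{\pm 1}$ for a parameter $t$ at $y$, and the others are units at $y$.
\end{itemize}
\end{lemma}
\begin{proof}
Write $u_i = a_i/b_i$, where $a_i, b_i$ are sections of a high power of an ample line bundle that define divisors. The $2n$--tuples of such sections form an open subset of an affine space over $A_0$. The sum of the $2n$ universal divisors is finite over it, so it splits as required in (i) over an \'etale neighbourhood $W$ of the given tuple. Part (ii) is Bertini's theorem on $C_{\mathrm{red}}$.
\end{proof}
A function on $W$ is determined by its values at the points $w$ in (ii).

\subsection{Borel subgroups}
For inner forms, the next lemma is due to Drinfeld and Simpson \cite{DS} on smooth curves, and to Belkale and Fakhruddin \cite{BF} in general. We follow their reduction to the normalisation.

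\begin{lemma} \label{borel}
A reductive group scheme $G$ over $C$ has a Borel subgroup \'etale locally on $S$.
\end{lemma}
\begin{proof}
Let $\mathcal B \to C$ be the scheme of Borel subgroups, with relative tangent bundle $\mathcal T$. The $S$--scheme of its sections is smooth at each $\sigma$ with $H^1(\sigma^* \mathcal T) = 0$. So it suffices to find one such $\sigma$ over an algebraically closed field. Isolated points of $C$ can be ignored.

Let $\mathcal N$ be the nilradical of $\O_C$. By deformation theory it is enough to find $\sigma$ over $C_{\mathrm{red}}$ with $H^1(\sigma^*\mathcal T \otimes \mathcal N^i/\mathcal N^{i+1}) = 0$ for all $i \geq 0$. Choose a section of $\mathcal B$ over the conductor subscheme of $C_{\mathrm{red}}$. This prescribes finitely many jets on the normalisation $X$, and a section over $X$ with these jets descends to $C_{\mathrm{red}}$. Each $\mathcal N^i/\mathcal N^{i+1}$ receives a map with finite cokernel from the direct image of a vector bundle on $X$. Hence we only need sections over $X$ with given jets and with $\sigma^* \mathcal T$ arbitrarily positive. We may assume that $X$ is connected, with function field $F$.

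The group $G_F$ has opposite Borel subgroups $B^\pm$ \cite[8.6]{BS}. Let $\lambda: \Gm \to B^+ \cap B^-$ be the sum of the positive coroots. As $\mathcal B_F$ is rational, weak approximation gives $b \in \mathcal B(F)$ that has the given jets and is opposite to both $B^\pm$. If $f \in F^*$ is close to $1$ at the points in question, then $\sigma = \lambda(f) b$ has the same jets.

Over a finite \'etale cover of $X$, the bundle $\mathcal T$ is filtered by line bundles indexed by the positive roots $\alpha$. They have degree $2\langle \alpha, \lambda \rangle > 0$ on the orbit map $\PP^1_F \to \mathcal B_F$, $t \mapsto \lambda(t) b$. This map extends to a fixed blow-up of $X \times \PP^1$, and the graph of $f$ has multiplicity at most one at each centre. So the degrees of these line bundles along $\sigma$ are positive multiples of $\deg f$, up to a bounded error. Now take $\deg f$ large.
\end{proof}

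\begin{cor} \label{trivial}
Let $G$ be semisimple and simply connected, and let $A$ be strictly henselian. Then each $G$--torsor on $C_A$ is trivial over each $\O_\Sigma$.
\end{cor}
\begin{proof}
By Lemma \ref{borel}, applied to $G$ and to its twist, the torsor reduces to a Borel subgroup. That subgroup is an extension of a Weil restriction of $\Gm$ by a successive extension of vector groups. Its torsors over semilocal rings are trivial.
\end{proof}

\begin{lemma} \label{perfect}
Let $R$ be a semilocal ring with infinite residue fields. Let $G$ be semisimple and simply connected over $R$, with opposite Borel subgroups $TU^\pm$. Then $G(R)$ is perfect, and it is generated by $U^+(R)$ and $U^-(R)$.
\end{lemma}
\begin{proof}
The group $G(R)$ is generated by $U^\pm(R)$ and $T(R)$ \cite[XXVI, 5.2]{SGA}. The torus $T$ is a product of maximal tori of groups $\SL_2$ and $\mathrm{SU}_3$ over finite \'etale $R$--algebras. In $\SL_2$, diagonal matrices are products of elementary ones.

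Let $\mathrm{SU}_3$ belong to the quadratic algebra $R''$. Each unit $b \in R''$ with $b + \bar b = -1$ gives an element $u(1,b)$ of $U^+$, and $U^- u(1,b) U^-$ contains an antidiagonal matrix with corner entry $b$. So the quotient of two such units, viewed in the torus $(R'')^*$, lies in the group generated by $U^\pm$. If $c$, $c - 1$ and $c - \bar c$ are units, then $b = (\bar c - 1)/(c - \bar c)$ and $cb$ are two such units. These $c$ generate $(R'')^*$.

Finally, let $\lambda$ be the sum of the positive coroots, and let $a \in R^*$ be such that $a^{\langle \alpha, \lambda\rangle} - 1$ is a unit for all roots $\alpha$. Then $U^\pm(R)$ are generated by commutators with $\lambda(a)$.
\end{proof}

\section{The simply connected case} \label{sec:sc}
In this section $G$ is a semisimple simply connected group scheme over $C$. We first classify the line bundles on $\M_G$ by reciprocity laws for the Schur multiplier of $G$. In Subsection \ref{sub:K2} we compare these with reciprocity laws for $K_2$. Line bundles on $\M_G$ will be rigidified along the trivial torsor.

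\subsection{Reciprocity laws}
For an abstract group $\Pi$, write $\Pi = P/Q$ with $P$ free on the set $\Pi$, and put $\Pi^\sharp := [P,P]/[P,Q]$. Hopf's formula gives a central extension
\[
 1 \longto H_2(\Pi, \Z) \longto \Pi^\sharp \longto [\Pi, \Pi] \longto 1 .
\]
It is functorial and commutes with filtered colimits. It maps canonically to every central extension of $\Pi$, by taking commutators of lifts. If $\Pi$ is perfect, it is the universal central extension.

We consider two functors on schemes $Y$ over $C$. One is $H_G(Y) := H_2(G(Y), \Z)$. The other is $K_2(Y)$, the quotient of $\O(Y)^* \otimes \O(Y)^*$ by the Steinberg relations.

\begin{defn} \label{def:rec}
Let $\mathcal F$ be $H_G$ or $K_2$. A \emph{reciprocity law} for $\mathcal F$ consists of homomorphisms
\[
 r_x: \mathcal F(K) \longto A^*,
\]
one for each Artinian point $A$ of $S$ and each closed point $x \in C_A$, such that:
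\begin{itemize}
\item[a)] $r_x$ is trivial on the image of $\mathcal F(\O_x)$.
\item[b)] $\prod_x r_x = 1$ for each $A$.
\item[c)] Let $S'$ be a test scheme, let $D, D'$ be disjoint divisors on $C_{S'}$, and let $z \in \mathcal F(C_{S'} \setminus (D \cup D'))$. Then some unit $r_D(z) \in \O(S')^*$ has the value $\prod_{x \in D_A} r_x(z)$ at each Artinian point $A$ of $S'$.
\end{itemize}
The reciprocity laws on the curves $C_{S'}$ form an \'etale sheaf $\Rec(\mathcal F)$ on test schemes. A reciprocity law for $K_2$ is called a \emph{level}, and $\Lev_C := \Rec(K_2)$.
\end{defn}
The unit in (c) is unique. So (c) can be checked \'etale locally on $S'$. Given (a), it can also be checked after enlarging $D$ and $D'$ to disjoint divisors. The model for a level is the Contou-Carr\`ere symbol \cite{CC} on a smooth curve.

\subsection{Grassmannians}
Let $D$ be a divisor on $C_{S'}$. We denote by $\Gr_D$ the functor on test schemes over $S'$ that classifies $G$--torsors with a trivialisation outside $D$. It depends only on the support of $D$, and it has a base point $1$. If $D'$ is disjoint from $D$, then $\Gr_{D \cup D'} = \Gr_D \times \Gr_{D'}$. The group $G(C_{S'} \setminus (D \cup D'))$ acts on each factor by regluing. The diagonal action changes only the trivialisation.

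\begin{lemma} \label{chain}
Let $y \in \Gr_D(S')$, and let $D'$ be disjoint from $D$. \'Etale locally on $S'$, there is a divisor $D^+ \supseteq D$ disjoint from $D'$ such that $y$ is joined to $1$ by a chain of morphisms $\PP^1_{S'} \to \Gr_{D^+}$, with endpoints at $0, 1 \in \PP^1$. If $S'$ is an Artinian point, one can take $D^+ = D$.
\end{lemma}
\begin{proof}
We may assume that $S' = \Spec A$ is strictly henselian and that $D$ has a single closed point $x$. The henselisation $\O^h$ of $C_A$ at $x$ is strictly henselian, so $G$ is split and all torsors are trivial over it. Call $f \in \O^h$ regular if it is not a zero divisor on the closed fibre. Then $\O^h/f$ is finite and flat over $A$, and it defines a divisor on $C_A$ with no closed point other than $x$.

Inverting all regular elements gives a semilocal ring. By Lemma \ref{perfect}, $y$ is therefore obtained by gluing with a product of root elements $x_{\alpha_i}(a_i/f)$. Here $a_i \in \O^h$, and $f$ is a regular multiple of the equation of $D$. Let $D^+$ be the divisor of $f$. Since $a/f = (1 + af)/f^2 - 1/f^2$, we may assume that each factor is $x_\alpha(1/f')$, with $f'$ a unit times $f^2$. Now
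\[
 \begin{pmatrix} 1 & t/f' \\ 0 & 1 \end{pmatrix}
 \begin{pmatrix} 0 & -t \\ t^{-1} & f' \end{pmatrix}
 = \begin{pmatrix} 1/f' & 0 \\ t^{-1} & f' \end{pmatrix},
\]
and the second matrix lies in $\SL_2(\O^h[t^{\pm 1}])$. Hence for $g \in G(\O^h[1/f])$ the map $t \mapsto g\, x_\alpha(t/f') \cdot 1$ extends from $\mathbb A^1$ to $\PP^1$. These maps form the chain.
\end{proof}

\begin{lemma} \label{square}
\begin{itemize}
\item[i)] Every function on $\Gr_D$ comes from $S'$.
\item[ii)] Let $\calL$ be a rigidified line bundle on $\M_G$. On $\Gr_D \times \Gr_{D'}$ there is a canonical isomorphism $\calL(y, y') \cong \calL(y, 1) \otimes \calL(1, y')$.
\end{itemize}
\end{lemma}
\begin{proof}
Part (i) can be checked at Artinian points, where it follows from Lemma \ref{chain}.

For (ii), change the base so that $y' \in \Gr_{D'}(S')$. A line bundle on $\PP^1 \times Y$ is of the form $\O(n) \boxtimes L$ with $n$ locally constant. So its restrictions to $0$ and $1$ are isomorphic, functorially in $Y$. Apply this to a chain from $y'$ to $1$ whose divisor avoids $D$. It shows that $\calL(-, y')$ and $\calL(-,1) \otimes \calL(1,y')$ are isomorphic on $\Gr_D$, \'etale locally on $S'$. By (i), there is exactly one such isomorphism that is the identity at $y = 1$. It therefore descends to $S'$ and is functorial in $y'$.
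\end{proof}

Put $\Pi := G(C_{S'} \setminus (D \cup D'))$. For $g \in \Pi$ we have $\calL(gy, g \cdot 1) = \calL(y, 1)$. By Lemma \ref{square}, the action of $g$ on $\Gr_D$ thus lifts to $\calL$ locally on $S'$, uniquely up to a unit. Commutators of lifts are unique, so $\Pi^\sharp$ acts canonically on $\calL|_{\Gr_D}$. Its subgroup $H_2(\Pi, \Z)$ acts through a character
\[
 r^{\calL}_D: H_G(C_{S'} \setminus (D \cup D')) \longto \O(S')^* .
\]
This action is compatible with base change and with enlarging $D$ and $D'$. By Lemma \ref{square}(ii), $r^\calL_D$ is multiplicative for disjoint decompositions of $D$.

Over an Artinian point, let $r^\calL_x$ be this character for a divisor supported at $x$. Put $r^\calL_x := 1$ if $x$ is an associated point. Then $r^\calL$ is a reciprocity law. Condition (c) has just been shown. Condition (a) holds because $G(\O_x)$ fixes the base point, so that its lifts can be normalised there. Condition (b) holds because $G(C_A \setminus D)$ acts tautologically on the pullback of $\calL$ to $\Gr_D$.

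\subsection{Line bundles from reciprocity laws}
\begin{thm} \label{thm:sc}
Let $G$ be semisimple and simply connected over a curve $C \to S$.
\begin{itemize}
\item[i)] $\Gamma(\M_G \times_S S', \O) = \Gamma(S', \O)$ for every test scheme $S'$.
\item[ii)] The map $\calL \mapsto r^\calL$ is an isomorphism $\relPic(\M_G) \to \Rec(H_G)$.
\end{itemize}
\end{thm}
\begin{proof}
By Corollary \ref{trivial}, each Artinian point of $\M_G$ lifts to some $\Gr_D$. So (i) follows from Lemma \ref{square}(i). For (ii) we construct an inverse. Let $r$ be a reciprocity law for $H_G$.

\emph{Step 1: Artinian points.} Fix an Artinian point $A$. The groups $G(K)$ and $G(\O_x)$ are perfect by Lemmas \ref{borel} and \ref{perfect}. Push out $G(K)^\sharp$ along $r_x$. By (a), the resulting extension of $G(K)$ by $A^*$ splits canonically over $G(\O_x)$. Form the restricted product over all $x$ with respect to these splittings, and multiply the central factors together. This gives a central extension
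\[
 1 \longto A^* \longto \mathcal E \longto {\prod_x}' G(K) \longto 1 .
\]
It is split over $\prod_x G(\O_x)$. By (b), it is also split over the diagonal $G(K)$.

Given a torsor $E$ on $C_A$, choose trivialisations $e$ over $K$ and $e_x = e g_x$ over $\O_x$. Let $L_E$ be the fibre of $\mathcal E$ over $(g_x)$. Due to the two splittings, this $A^*$--torsor is independent of the choices.

\emph{Step 2: presentations.} A \emph{presentation} of a torsor $E$ on $C_{S'}$ is a tuple $p = (D, D', e, e', \gamma)$. Here $D$ and $D'$ are disjoint divisors, $e$ and $e'$ are trivialisations outside $D$ and $D'$ respectively, and $\gamma \in G(C_{S'} \setminus (D \cup D'))^\sharp$ lifts the element $g$ with $e' = eg$.

Presentations exist \'etale locally on $S'$. Over a strictly henselian base they can even be chosen to avoid a given finite set $\Xi$ of closed points. Indeed, choose $e$ over $\O_\Xi$, and a divisor $D$ avoiding $\Xi$ outside which $e$ is defined. Then choose $e'$ near $\Xi \cup D$, and $\gamma$ in $G(\O_\Xi)^\sharp$. All three are defined outside one divisor that contains $D$ and avoids $\Xi$. Replace $D$ by the connected components of that divisor which meet $D$, and let $D'$ consist of the others.

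At each Artinian point, $p$ defines an element $\sigma(p) \in L_E$. Namely, take $e_x = e'$ and the component $\gamma$ for $x \in D$, and take $e_x = e$ and the component $1$ otherwise. Consider the following moves.
\begin{enumerate}
\item Enlarge $D$ and $D'$.
\item Replace $(e', \gamma)$ by $(e'h, \gamma\eta)$, where $\eta \in G(C_{S'} \setminus D')^\sharp$ lifts $h$.
\item Replace $(e, \gamma)$ by $(eh^{-1}, \eta\gamma)$, where $\eta \in G(C_{S'} \setminus D)^\sharp$ lifts $h$.
\item Replace $\gamma$ by $z\gamma$, where $z \in H_G(C_{S'} \setminus (D \cup D'))$.
\end{enumerate}
By the definition of the splittings, the first three moves preserve $\sigma(p)$. The last one multiplies it by the value of the unit $r_D(z)$.

Any two presentations $p_1, p_2$ of $E$ are related by these moves, \'etale locally on $S'$. To see this, let $S'$ be strictly henselian. Suppose first that $D_1 \cup D_2$ is disjoint from $D_1' \cup D_2'$. By (1) we may assume that the divisors agree. The element relating $e_1$ and $e_2$ is a product of commutators in $G(\O_{\Sigma'})$, where $\Sigma'$ is the set of closed points of $D'$. So after enlarging $D$, move (3) makes $e_1 = e_2$. In the same way (2) makes $e_1' = e_2'$, and (4) then makes $\gamma_1 = \gamma_2$. In general, compare both presentations with a third one that avoids all four divisors.

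It follows that the ratios $\sigma(p_1)/\sigma(p_2)$ are the values of a unit on $S'$. These units satisfy the cocycle condition, since they do so at Artinian points. They define a line bundle $\calL^r$ on $\M_G$ with local generators $\sigma(p)$. It is rigidified by the trivial presentation of the trivial torsor.

\emph{Step 3: $\calL \cong \calL^r$ for $r = r^\calL$.} Given a presentation $p$, apply $\gamma$ to the generator of $\calL$ at $1 \in \Gr_D$. We get a generator $\tau(p)$ of $\calL$ at $g \cdot 1 = (E, e)$. It is unchanged by (1). It is unchanged by (2), since $\eta$ is a product of commutators of elements fixing $1$. It is unchanged by (3), since there $\eta$ acts tautologically. Move (4) multiplies it by $r_D(z)$. So $\sigma(p) \mapsto \tau(p)$ is an isomorphism.

\emph{Step 4: $r^\calL = r$ for $\calL = \calL^r$.} Fix an Artinian point and a divisor $D_0$ supported at $x$. Let $\eta \in G(K)^\sharp$ lift $h$. It is defined outside $D_0 \cup D_0'$ for some $D_0'$ disjoint from $D_0$. A point $y = (E, e)$ of $\Gr_{D_0}$ has, \'etale locally, a presentation with the same $e$ and with $D \supseteq D_0$, $D' \supseteq D_0'$. Replacing $\gamma$ by $\eta\gamma$ gives a presentation of $hy$, and hence an isomorphism $\calL^r(y) \to \calL^r(hy)$.

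At Artinian points this isomorphism is left multiplication by $\eta$ in the component $x$ of $\mathcal E$. So it is independent of the presentation. We obtain an action of $G(K)^\sharp$ on $\calL^r|_{\Gr_{D_0}}$ in which $H_G(K)$ acts by $r_x$. As $G(K)^\sharp$ is perfect, this is the canonical action.
\end{proof}

\subsection{Comparison with $K_2$} \label{sub:K2}
We use the following extension to rings of the theorems of Steinberg and Matsumoto; see \cite{St1, St2}, \cite[\S 3]{vdK}, and also \cite{Sch} for $\SL_2$. Type $C$ means $C_n$ with $n \geq 1$. The basic form $b$ on the coroot lattice is the Weyl invariant form with $b(\alpha^\vee, \alpha^\vee) = 2$ for long roots $\alpha$.

\begin{thm}[Stein, van der Kallen] \label{vdK}
Let $\bG$ be split, simply connected and almost simple. Let $R$ be a semilocal ring with infinite residue fields; in type $C$, let it be a product of local rings. Then $H_2(\bG(R), \Z)$ is generated by the Steinberg symbols $c(u,v)$, $u, v \in R^*$, of a long root. They satisfy
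\begin{gather}
 c(u,v)\, c(uv,w) = c(u,vw)\, c(v,w), \label{S1}\\
 c(u, vz^2) = c(u,v)\, c(u,z^2), \qquad c(u, (1-u)v) = c(u,v) \label{S2}
\end{gather}
whenever the arguments are units. The rule $c(u,v) \mapsto \{u,v\}$ defines a homomorphism $s: H_2(\bG(R), \Z) \to K_2(R)$, which is bijective unless $\bG$ has type $C$. For cocharacters $\lambda, \mu$ of the maximal torus, $s$ maps the commutator of lifts of $\lambda(u)$ and $\mu(v)$ to $\{u,v\}^{b(\lambda,\mu)}$.
\end{thm}

If $R$ is a product of local rings, then $s$ is invariant under all automorphisms of $\bG_R$. Indeed, up to inner automorphisms they preserve the torus and the form $b$, and outside type $C$ the commutators in the theorem generate $K_2(R)$. In type $C$ one uses $\Sp_{2n} \subset \SL_{2n+1}$.

If $a$ and $a^2 - 1$ are units, the canonical lift of $x_\alpha(f)$ is the commutator of lifts of $\alpha^\vee(a)$ and $x_\alpha(f/(a^2-1))$. So $c(u,v)$ is an explicit word in commutators. It defines an element of $H_2(\SL_2(R), \Z)$ for every ring $R$ containing such an $a$.

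We can write $G$ as the Weil restriction of a group scheme with absolutely almost simple fibres along a finite \'etale cover $C' \to C$ \cite[XXIV, \S 5]{SGA}. The two groups have the same moduli stack. In the proofs of this subsection we replace $C$ by $C'$. Then $G$ is split and almost simple over each $\Oh_x$, so $s: H_G(K_x) \to K_2(K_x)$ is canonically defined.

\begin{lemma} \label{complete}
Let $r = r^\calL$, and let $x \in C_A$ be a closed point that is not associated. Then $r_x$ extends canonically to a character $\hat r_x$ of $H_G(K_x)$. It is trivial on the image of $H_G(\Oh_x)$, and $\hat r_x(c(u,v))$ is locally constant in $u, v \in K_x^*$.
\end{lemma}
\begin{proof}
Let $D$ be supported at $x$. The group $G(K_x)$ acts on $\Gr_D$ by formal gluing, and each point with values in a test scheme has an open stabiliser. By Lemma \ref{perfect}, $G(K)$ is dense in $G(K_x)$. Hence $G(\O_x)$ is dense in $G(\Oh_x)$.

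For $h \in G(\O_x)$, let $\hat h$ be the lift to $\calL$ that is the identity over $1$. Given a point $y$ of $\Gr_D$, we claim that $\hat h$ is the identity over $y$ for all $h$ close to $1$. It is enough to check this at finitely many Artinian points. There $y$ is joined to $1$ by a chain of lines. If $h$ is close to $1$, it fixes the chain, and $\hat h$ acts by a constant along each line. This proves the claim.

By the claim, $h \mapsto \hat h$ extends to $G(\Oh_x)$ by taking limits. So every element of $G(K_x) = G(K) G(\Oh_x)$ lifts to $\calL$. The lifts form a central extension of $G(K_x)$ by $A^*$ that is split over $G(\Oh_x)$. It defines $\hat r_x$. The claim for $y = g^{-1} \cdot 1$ shows that conjugation by $g$ preserves the splitting near $1$. So the extension is a topological group in which $A^*$ is discrete, and words in commutators are continuous.
\end{proof}

\begin{thm} \label{thm:K2}
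Assume the following condition.
\begin{itemize}
\item[$(*)$] Each geometric fibre of $C$ of characteristic $2$ over which $G$ has a factor of type $C$ is generically reduced.
\end{itemize}
Then each $\hat r_x$ factors through a character of $K_2(K_x)$. The restrictions $\kappa_x$ of these characters to $K_2(K)$ form a level $\kappa$ on $C'$, and $r \mapsto \kappa$ is an isomorphism
\[
 \relPic(\M_G) \cong \Rec(H_G) \longto \Lev_{C'} .
\]
\end{thm}
\begin{proof}
\emph{Step 1: the factorisation.} Only type $C$ needs an argument. Fix $A$ and $x$, and take $S = \Spec A$. Choose a long root subgroup $\SL_2 \to G$ outside a divisor that avoids $x$; this is possible by Lemma \ref{borel}. By \eqref{S1}, the element
\[
 \beta(u,v,w) := \frac{c(uv,w)}{c(u,w)\,c(v,w)} = \frac{c(u,vw)}{c(u,v)\,c(u,w)}
\]
is symmetric in its arguments. By \eqref{S2}, it depends only on their classes modulo squares. These elements generate the kernel of $s$. By continuity it suffices to show that $r_x(\beta(u,v,w)) = 1$ for $u,v,w \in K^*$.

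Lemma \ref{generic} and condition (c) reduce this to the following case. The point is a general point $y$ at which our $\SL_2$ is defined, $u = t$ is a parameter at $y$, and $v, w$ are units at $y$. For $a \in \Oh_y^*$ put $f(a) := \hat r_y(c(t,a))$. Symbols of two units are killed by $\hat r_y$, so \eqref{S1} gives
\[
 \hat r_y(c(at, a')) = f(aa')/f(a) \qquad\text{for } a, a' \in \Oh_y^*.
\]
By \eqref{S2}, $f$ is therefore invariant under multiplication by $1 - at$ for each unit $a$. These elements generate $1 + t\Oh_y$. Hence
\[
 \hat r_y(\beta(t,v,w)) = f(vw) f(v)^{-1} f(w)^{-1}
\]
depends only on $w$ modulo $t$. It is trivial if $w$ is a square modulo $t$. That always holds if $2 \in A^*$. Otherwise $\Oh_y/t = A$ by $(*)$, and it holds after a finite flat extension of $A$.

\emph{Step 2: $\kappa$ is a level, and it determines $r$.} Condition (a) follows from Lemma \ref{complete}. By Lemma \ref{borel}, the highest root gives a subgroup $\SL_2 \to G$ outside some divisor $D_0$, \'etale locally on $S$. For this subgroup, $\kappa_x\{u,v\} = r_x(c(u,v))$. This proves (b). It also proves (c), once $D \cup D'$ has been enlarged to contain $D_0$. If $\kappa$ is trivial, then $\hat r_x$ kills all symbols by continuity, so $r$ is trivial.

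\emph{Step 3: surjectivity.} Let $\kappa$ be a level. Suppose first that $G$ is split and not of type $C$. Then $\kappa_x \circ s$ satisfies (a) and (b). It satisfies (c) because each element of $H_G$ becomes a product of symbols after \'etale localisation and enlarging the divisors. So it is a reciprocity law with level $\kappa$.

In general we may work \'etale locally on $S$. We claim that outside some divisor there is a homomorphism $\psi$ from $G$ to a split group $\bG'$, not of type $C$, which maps long root subgroups $\SL_2$ isomorphically to long root subgroups. Granting this, let $r'$ be the law for $\bG'$ with level $\kappa$, and put $r_x := r'_x \circ \psi$. The map $\psi$ commutes with $s$ over $K_x$. So $r_x$ factors through a character of $K_2(K_x)$ that kills $K_2(\Oh_x)$, and (a) follows. Conditions (b) and (c) are inherited from $r'$, and $r$ has level $\kappa$.

It remains to find $\psi$. Let $S$ be strictly henselian, and let $\bG$ be the split form of $G$. By Lemma \ref{borel} and \cite[XXIV, \S 3]{SGA}, a form of $\bG$ over $C$ is determined over the semilocal ring $K$ by its torsor under $\mathrm{Out}(\bG)$. If $\mathrm{Out}(\bG) = 1$, we take the identity of $\bG$, or $\Sp_{2n} \subset \SL_{2n+1}$ in type $C$. In the other cases we use the inclusions
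\[
 A_n \subset B_{n+1}, \qquad E_6 \subset E_7, \qquad D_n \subset B_n \ (n \geq 5), \qquad D_4 \subset F_4
\]
given by long roots. In each of them $\mathrm{Out}(\bG)$ lifts to a group of automorphisms of the pair $\bG \subset \bG'$. One takes the Chevalley involution in the first two cases, a reflection in the third, and the permutations of the diagonal idempotents of the Albert algebra in the last. Twist the pair by the $\mathrm{Out}(\bG)$--torsor of $G$. Over $K$ the twist of $\bG$ is $G$, and the twist of $\bG'$ is split because $\mathrm{Out}(\bG') = 1$.
\end{proof}

\begin{rem} \label{twist}
A $G$--torsor $E$ gives an equivalence $\M_G \cong \M_{G_E}$, where $G_E$ is the twisted group. By Theorem \ref{thm:sc} it identifies $\Rec(H_G)$ with $\Rec(H_{G_E})$. Under $(*)$, this is the identity of $\Lev_{C'}$. Indeed, over an Artinian point, a trivialisation of $E$ over $K$ identifies $G_E(K)$ with $G(K)$. It identifies the Grassmannian of $G_E$ at $x$ with a slice $\Gr_D \times \{y'\}$ for $G$. By Lemma \ref{square}(ii), the two central extensions agree.
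\end{rem}

\section{Levels on a curve over a field} \label{sec:lev}
In this section $C$ is a curve over an algebraically closed field $k$, with one-dimensional irreducible components $C_1, \ldots, C_r$. We compute $\Lev_C(B)$ for $k$--algebras $B$ of finite type. The rings $\O_x$ and $K$ are those of $C$ itself, unless an Artinian point is specified.

\subsection{Multiplicities} \label{sub:mult}
Let $\kappa \in \Lev_C(B)$, and let $t$ be a parameter at a general point $x \in C$. For a unit $a$ at $x$ we have $\{t, 1 - at\} = \{a, 1-at\}^{-1}$, and $\kappa_x$ kills this symbol. So for a unit $u$ at $x$, the value $\kappa_x\{t,u\}$ depends only on $u$ modulo $t$, also after base change. By (c) we get a homomorphism of group schemes over $B$
\[
 \chi_{x,t}: (\Gm \times U_{x,t})_B \longto (\Gm)_B, \qquad u \longmapsto \kappa_x\{t,u\}.
\]
Here $\Gm \times U_{x,t}$ is the algebraic group of units of $\O_x/t$. The factor $U_{x,t}$ is smooth, connected and unipotent.

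\begin{lemma} \label{chi}
If all $\chi_{x,t}$ are trivial, then $\kappa$ is trivial.
\end{lemma}
\begin{proof}
Apply Lemma \ref{generic} with $A_0 = k$ to the two entries of a symbol at an Artinian point of $\Spec B$. The unit $\kappa_D\{U_1,U_2\}$ on $W \times \Spec B$ is $1$ along $\{w\} \times \Spec B$ for a dense set of $w \in W(k)$. So it is $1$.
\end{proof}

On $\Gm$, the character $\chi_{x,t}$ is given by an integer that is locally constant on $\Spec B$. By (a), this integer does not depend on $t$. Condition (c) for the function $t - \tau$, with $\tau$ a variable, shows that it equals the integer at almost all points of the component $C_i$ through $x$. So it depends only on $i$. We call it the \emph{multiplicity} $n_i(\kappa)$, with the sign fixed below.

Suppose that $\kappa$ is the level of a line bundle $\calL$, and let $\lambda, \mu$ be cocharacters at $x$. For a constant $a$, the commutator of lifts of $\mu(a)$ and $\lambda(t)$ is the scalar by which $\mu(a)$ acts on $\calL$ at $\lambda(t) \cdot 1$. By Theorem \ref{vdK}, this action has weight $\pm n_i(\kappa)\, b(\lambda, \mu)$.

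Now let $\calL$ be the inverse determinant of cohomology of a representation, taken on the normalisation of $(C_i)_{\mathrm{red}}$. Then the weight is $\pm\sum_\nu \nu(\lambda)\nu(\mu)$, where $\nu$ runs over the weights of the representation. All signs here are universal. We fix the sign of $n_i$ so that $n_i(\kappa)$ is the Dynkin index of the representation. The other multiplicities of this $\calL$ vanish. In particular, the standard representation of $\SL_3$ gives levels $\kappa_i$ with $n_j(\kappa_i) = \delta_{ij}$.

\begin{thm} \label{thm:lev}
Let $\Lev^0_C$ be the kernel of $(n_1, \ldots, n_r)$. Then $\Lev_C \cong \Z^r \times \Lev_C^0$.
\begin{itemize}
\item[i)] $\Lev_C^0(B) = 0$ if $B$ is reduced.
\item[ii)] $\Lev_C^0 = 0$ if $C$ is generically reduced.
\item[iii)] $\Lev_C$ is representable by a scheme locally of finite type over $k$ if and only if $\Lev_C^0 = 0$.
\end{itemize}
\end{thm}
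\begin{proof}
The $\kappa_i$ give the splitting. For (i)--(iii) we apply Lemma \ref{chi}. In case (i), $U_{x,t}$ has no characters over $B$. In case (ii), $U_{x,t}$ is trivial.

If $\Lev_C$ is representable, then $\Lev_C^0$ is a finite group scheme by (i). Its universal point gives homomorphisms from the groups $U_{x,t}$ to its Cartier dual. These are trivial, since $U_{x,t}$ is smooth and connected. So the universal point is trivial.
\end{proof}

\subsection{Characteristic zero}
\begin{thm} \label{thm:char0}
Suppose that $k$ has characteristic zero. Put
\[
 \mathbf H := \coker\big(d: H^1(C, \O_C) \to H^1(C, \Omega^1_{C/k})\big),
\]
and let $V \subseteq \mathbf H^*$ be the annihilator of the first Chern classes of line bundles on $C$. Then $\dim V = \dim \mathbf H - r$, and there is a functorial isomorphism
\[
 \Lev^0_C(B) \cong V \otimes_k \Nil(B).
\]
\end{thm}
\begin{proof}
For a coherent sheaf $\mathcal F$, the group $H^1(C, \mathcal F)$ is the cokernel of the map from $\mathcal F_K$ to $\bigoplus_x \coker(\mathcal F_{\O_x} \to \mathcal F_K)$. So an element $\lambda \in \mathbf H^*$ is a family of linear forms $\lambda_x$ on $\Omega^1_{K/k}$ that kill $dK$ and $\Omega^1_{\O_x/k}$ and have sum zero. By Serre duality, $\lambda_x = \res_x \circ\, \varphi$ for a homomorphism $\varphi: \Omega^1_C \to \omega_C$ to the dualising sheaf. This formula defines $\lambda_x$ for all closed $x$ on the forms over $\bar K$, the product of the local rings at the generic points of the $C_i$. The extended $\lambda_x$ still kill exact forms.

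\emph{Step 1: the space $V$.} Choose a finite map $z: C \to \PP^1$. The quotient $F := \bar K_{\mathrm{red}}$ is \'etale over $k(z)$, so it lifts uniquely to a $k(z)$--subalgebra of $\bar K$. The composite of $\varphi|_{\Omega^1_F}$ with the trace $\omega_{\bar K} \to \Omega^1_F$ is multiplication by some $c \in F$. Thus
\[
 \lambda_x(\eta) = \sum_{y} \res_y(c\eta) \qquad\text{for } \eta \in \Omega^1_F,
\]
where $y$ runs over the branches at $x$. Since exact forms are killed, $dc = 0$. So $c = (c_i) \in k^r$. Residues on the normalisation show that every $c \in k^r$ occurs.

Each unit of $\bar K$ is uniquely $u_0 e^m$, with $u_0 \in F^*$ and $m$ nilpotent. Hence $\lambda_x(\dlog t) = c_i$ for a parameter $t$ at a general point of $C_i$. The divisors defined by parameters generate $\Pic(C)$. Therefore $V$ is defined by $c = 0$, and it has codimension $r$.

\emph{Step 2: the derivative of a level.} Let $\kappa \in \Lev_C^0(B)$. It kills every symbol $\{u,a\}$ in which $a$ is a unit on the base. Indeed, $a \mapsto \kappa_D\{u,a\}$ is a character of $\Gm$ that is trivial at all geometric points, by Theorem \ref{thm:lev}(i).

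The kernel of $K_2(K[\varepsilon]) \to K_2(K)$ is $\Omega^1_{K/\Z}$, with $\{1 + \varepsilon f, v\}$ corresponding to $f \dlog v$ \cite{Bl, GT}. So we can define additive maps $\lambda_x: \Omega^1_{K/\Z} \to \Nil(B)$ by
\[
 \kappa_x\{1 + \varepsilon f, v\} = 1 + \varepsilon \lambda_x(f \dlog v) .
\]
Rescaling $\varepsilon$ shows that they are $k$--linear. They kill forms that are regular at $x$, and their sum is zero. By the previous paragraph they kill $K\,dk$ and $\dlog K^*$.

They also kill exact forms. Let $v \in K^*$, and let $\tau$ be a variable. \'Etale locally near $\tau = 0$, the symbol $\{1 + \tau v, v\}$ is defined outside disjoint divisors $D$ and $D'$, where $D$ is the part that specialises to $x$. For $\tau \neq 0$ it equals $\{1 + \tau v, -\tau\}^{-1}$. So $\kappa_D\{1 + \tau v, v\}$ is $1$ for $\tau \neq 0$, and hence everywhere. Putting $\tau = \varepsilon$ gives $\lambda_x(dv) = 0$.

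We have defined a homomorphism $\Lev_C^0(B) \to V \otimes \Nil(B)$. The derivative of $\chi_{x,t}$ is $f \mapsto -\lambda_x(f \dlog t)$. So the homomorphism is injective by Lemma \ref{chi}.

\emph{Step 3: integration.} Let $\lambda \in V$ and $\beta \in \Nil(B)$. Over an Artinian point $A$, extend $\varphi$ and the splitting $F \subseteq \bar K$ linearly over $A$. For units $u = u_0 e^m$ and $v = v_0 e^n$, put
\[
 \Psi(u,v) := m \dlog v - n \dlog u_0, \qquad \kappa_x\{u,v\} := \exp\big(\beta\, \lambda_x(\Psi(u,v))\big).
\]
This is Bloch's symbol. It is bimultiplicative. If $m$ and $n$ vary while $u_0$ and $v_0$ are fixed, the derivative of $\Psi$ is $\dot m \dlog v - \dot n \dlog u$ modulo exact forms. This vanishes if $v = 1 - u$. Moving $u$ linearly to $u_0$ thus proves the Steinberg relation.

Let $u$ and $v$ be units at $x$. Consider $\lambda_x(\Psi(u_\sigma, v_\tau))$ for $u_\sigma = 1 + \sigma(u-1)$ and $v_\tau = 1 + \tau(v - 1)$. This is a regular function on a product of two open subsets of $\mathbb A^1_A$ that contain $0$ and $1$. It vanishes on both axes. Its mixed derivative is $\lambda_x(f\,dg - f_0\,dg_0)$. Here $f = \partial_\sigma \log u_\sigma$ and $g = \partial_\tau \log v_\tau$, and $f_0, g_0$ are their components in the base change of $F$. The first term is killed because it is regular at $x$, and the second because $c = 0$. So the function vanishes, which proves (a).

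Condition (b) is the residue theorem. For (c), note that $\varphi(\Psi(u,v))$ is a section of $\omega_C \otimes \O_{S'}$ outside $D \cup D'$ and a fixed finite subset of $C$. After enlarging $D$, we may assume that each point of this subset is contained in $D$ or disjoint from it. The residue along $D$ is then a function on $S'$, as required.

So $\kappa$ is a level, and its multiplicities vanish. Modulo exact forms, $\Psi(1 + \varepsilon f, v)$ equals $\varepsilon(f \dlog v - f_0 \dlog v_0)$. Hence Step 2 maps $\kappa$ to $\lambda \otimes \beta$.
\end{proof}

\begin{example}
Let $\O_C = \O_X \oplus \mathcal N$, where $X$ is a smooth connected curve in characteristic zero and $\mathcal N$ is a line bundle of square zero. Then $\mathbf H = k \oplus H^1(X, \Omega^1_X \otimes \mathcal N)$, so $V = H^0(X, \mathcal N^{-1})$. For a simply connected almost simple group $G$ over $k$, the functor $\relPic(\M_G)$ is thus representable if and only if $H^0(X, \mathcal N^{-1}) = 0$. The plane double line has $\mathcal N = \O_{\PP^1}(-1)$ and $\dim V = 2$.
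\end{example}

\section{The reductive case} \label{sec:red}
Let $G$ now be a smooth affine group scheme over a curve $C \to S$, such that $G^0$ is reductive and $G/G^0$ is finite. The first subsection introduces the data that classify line bundles on $\M_G$. The second defines the N\'eron--Severi group on a smooth curve, and the third proves the main theorem.

We assume that $G^0$ has a Borel subgroup $B$ with a maximal torus $T \subseteq B$. This can be arranged \'etale locally on $S$ without changing $\M_G$. Indeed, Lemma \ref{borel} provides $B$. Its maximal tori form a torsor under its unipotent radical, and we twist $G$ by that torsor.

We denote by $N \subseteq G$ the normaliser of the pair $(B,T)$; it is an extension of $G/G^0$ by $T$. Let $\Gt$ be the simply connected cover of the derived group of $G^0$, and let $\Tt \subseteq \Gt$ be the preimage of $T$. If $\Delta \to C$ is the finite \'etale scheme of simple roots, then $\Tt$ is the Weil restriction of $\Gm$ from $\Delta$.

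\subsection{Cartan data}
An $N$--torsor $F$ gives twisted groups $\Tt_F \subseteq \Gt_F$. A $\Tt_F$--torsor $\xi$ gives a new $N$--torsor $\xi F$. Then $\Tt_{\xi F} = \Tt_F$, and $\Gt_{\xi F}$ is the twist of $\Gt_F$ by $\xi$.

An \emph{invariant level} $\kappa$ assigns to each $F \in \M_N(S')$ a reciprocity law $\kappa_F$ for $H_{\Gt_F}$. It must be compatible with isomorphisms and base change, and $\kappa_F$ must correspond to $\kappa_{\xi F}$ under Remark \ref{twist}. If $(*)$ holds, this simply means that $\kappa_F$ is a level on the curve of simple factors of $\Gt_F$, and that $\kappa_{\xi F} = \kappa_F$.

Let $\calL_F$ be the rigidified line bundle on $\M_{\Gt_F}$ constructed from $\kappa_F$ in Theorem \ref{thm:sc}. We denote by $\Theta_\kappa(\xi, F)$ its fibre at the torsor induced by $\xi$. On $\M_{\Gt_F} \cong \M_{\Gt_{\xi F}}$ there is then a canonical isomorphism
\begin{equation} \label{shift}
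 \calL_F \cong \Theta_\kappa(\xi,F) \otimes \calL_{\xi F} .
\end{equation}
In particular, $\Theta_\kappa(\xi'\xi, F) \cong \Theta_\kappa(\xi,F) \otimes \Theta_\kappa(\xi', \xi F)$.

\begin{defn}
A \emph{Cartan datum} consists of an invariant level $\kappa$, a line bundle $\ell$ on $\M_N$, and functorial isomorphisms
\[
 \rho_{\xi,F}: \ell(F) \otimes \Theta_\kappa(\xi,F) \longto \ell(\xi F)
\]
such that $\rho_{\xi'\xi, F} = \rho_{\xi', \xi F} \circ (\rho_{\xi,F} \otimes \mathrm{id})$. An isomorphism between Cartan data with the same level is an isomorphism of the line bundles $\ell$ that respects $\rho$.
\end{defn}

\subsection{N\'eron--Severi groups on a smooth curve} \label{sub:NS}
In this subsection $C$ is smooth and connected over an algebraically closed field $k$, and $G = G^0$. So $N = T$. Test schemes are of finite type over $k$.

The identity component $\M_T^0$ is a gerbe over a smooth connected group $J_T$, banded by the diagonalisable group $Z_T$ of global sections of $T$. Write $T$ as the quotient of a Weil restriction of $\Gm$ by a subtorus. This shows that $J_T$ is a quotient of a product of Jacobians, so it is an abelian variety. For $\Tt$ we get the product $J_\Delta$ of the Jacobians of the components $\Delta_i$ of $\Delta$. Let $\theta: J_\Delta \to J_\Delta^\vee$ be its principal polarisation.

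Each component $\M_T^\delta$ is a translate of $\M_T^0$. A line bundle $\ell$ on it has a weight $w \in X^*(Z_T)$. The bundle $\mathrm{mult}^*\ell \otimes \mathrm{pr}_1^*\ell^{-1} \otimes \mathrm{pr}_2^*\ell^{-1}$ descends to $J_T \times J_T$ and defines a symmetric homomorphism $\phi: J_T \to J_T^\vee$. As in \cite[\S 3]{BH}, the sequence
\begin{equation} \label{torus}
 0 \longto J_T^\vee \longto \relPic(\M_T^\delta) \xrightarrow{(w,\phi)} X^*(Z_T) \oplus \Hom^{\mathrm{sym}}(J_T, J_T^\vee) \longto 0
\end{equation}
is exact. Indeed, line bundles of weight zero descend to $J_T$. Moreover, each character of $Z_T$ extends to the fibre of $T$ at a point of $C$, and evaluation at that point gives a line bundle of this weight with $\phi = 0$.

The simple coroots and the simple roots define homomorphisms $\alpha^\vee: \Tt \to T$ and $\alpha: T \to \Tt$, whose composite $\alpha\alpha^\vee$ is an isogeny. We use the same letters for the induced maps, and a superscript $t$ for dual maps of abelian varieties. Let $\alpha_i^\vee: \Gm \to Z_T$ be given by the constant functions on $\Delta_i$. Let $d_i$ be the degree on $\Delta_i$ of the simple root line bundle of $G_F$, for $F \in \M_T^\delta$.

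Let $C'$ be the curve of simple factors of $\Gt$. For $m \in \Z^{\pi_0(C')}$ put
\[
 q_m(i) := m_j \cdot b(a^\vee, a^\vee)/2,
\]
where $\Delta_i$ lies over the component $C'_j$ and $a$ is a simple root in $\Delta_i$. We let $q_m$ act on the $i$th factor of $J_\Delta$ by $q_m(i)$.

\begin{defn} \label{def:NS}
The \emph{N\'eron--Severi group} $\NS(G, \delta)$ consists of all
\[
 (m, w, \phi) \in \Z^{\pi_0(C')} \oplus X^*(Z_T) \oplus \Hom^{\mathrm{sym}}(J_T, J_T^\vee)
\]
such that
\[
 \phi \circ \alpha^\vee = \alpha^t \circ \theta \circ q_m \qquad\text{and}\qquad \langle w, \alpha_i^\vee \rangle = -q_m(i)\, d_i \quad\text{for all } i.
\]
\end{defn}

By Theorems \ref{thm:K2} and \ref{thm:lev}(ii), levels on $C'$ are given by their multiplicities $m$. So we have line bundles $\Theta_m$ on $\M_{\Tt}^0 \times \M_T^\delta$. For $\ell$ on $\M_T^\delta$, put $\partial\ell(\xi, F) := \ell(\xi F) \otimes \ell(F)^{-1}$.

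\begin{lemma} \label{class}
The bundles $\partial \ell$ and $\Theta_m$ have the same invariants in \eqref{torus}, for the torus $\Tt \times T$, if and only if $(m, w(\ell), \phi(\ell)) \in \NS(G,\delta)$.
\end{lemma}
\begin{proof}
Both bundles are trivial along $\xi = 1$, so both have weight zero under $Z_T$. Their remaining invariants lie in torsion-free groups. For $\partial\ell$, these invariants are equivalent to the map $\phi(\ell)\alpha^\vee$ and the integers $\langle w(\ell), \alpha_i^\vee\rangle$. By linearity, it suffices to find for each $j$ a line bundle $\ell_j$ with $\partial\ell_j \cong \Theta_m$ that satisfies the equations of Definition \ref{def:NS}, where $m$ is a nonzero multiple of the $j$th basis vector.

Consider the inverse determinant of cohomology of the Lie algebra of the $j$th factor of $\Gt$. This is a line bundle on $\M_G$; let $\ell_j$ be its restriction to $\M_T^\delta$. By Subsection \ref{sub:mult}, its multiplicity $m_j$ is the Dynkin index of the adjoint representation, and its other multiplicities vanish. So $\partial \ell_j \cong \Theta_m$. For each simple root $a \in \Delta_i$ we have
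\begin{equation} \label{killing}
 \sum_\nu \nu(a^\vee)\, \nu = q_m(i)\, a,
\end{equation}
where $\nu$ runs over the roots of the $j$th factor in a fibre.

Now $\ell_j(F)$ is the inverse determinant of cohomology of the root line bundle of $G_F$, on the \'etale cover of $C$ formed by these roots. For a prime $l$ invertible in $k$, the rational Tate module of $J_T$ is $H^1(C, X_*(T) \otimes \mathbb Q_l(1))$. The Weil pairing of $\phi(\ell_j)$ on it is the cup product with respect to the form $\sum \nu \otimes \nu$. The same description applies to $\theta$. So \eqref{killing} gives the first equation.

Let $\delta(\nu)$ be the degree of the root line bundle on the component of $\nu$, divided by the degree of that component over $C$. This is linear in $\nu$. By Riemann--Roch and \eqref{killing},
\[
 \langle w(\ell_j), \alpha_i^\vee\rangle = -\sum_{a} \sum_\nu \nu(a^\vee)\,(\delta(\nu) + 1 - g_C) = -q_m(i) \sum_a \delta(a) = -q_m(i)\, d_i,
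\]
where $a$ runs over a fibre of $\Delta_i$.
\end{proof}

\subsection{The main result}
\begin{thm} \label{mainthm}
\begin{itemize}
\item[i)] For every curve $C \to S$ and every $G$ as above, the groupoid of line bundles on $\M_G$ is equivalent to the groupoid of Cartan data. The equivalence is compatible with tensor products and base change. It attaches to $\calL$ the reciprocity laws of its pullbacks to the stacks $\M_{\Gt_F}$, and its pullback $\ell$ to $\M_N$.
\end{itemize}
Now let $C$ be smooth and connected over an algebraically closed field $k$, and let $\M$ be a connected component of $\M_G$.
\begin{itemize}
\item[ii)] $\Gamma(\M, \O_\M) = k$, and $\relPic(\M)$ is representable by a scheme locally of finite type over $k$.
\item[iii)] If $G = G^0$, then some component $\M_T^\delta$ maps to $\M$. For each such $\delta$ there is an exact sequence of group schemes
\[
 0 \longto \ker\big((\alpha^\vee)^t: J_T^\vee \to J_\Delta^\vee\big) \longto \relPic(\M) \longto \NS(G,\delta) \longto 0 .
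\]
\item[iv)] In general $\M = [\M'/\Gamma]$, where $\Gamma$ is a finite group and $\M'$ is a component as in (iii) for a twist of $G^0$. The map $\relPic(\M) \to \relPic(\M')^\Gamma$ has kernel $\relHom(\Gamma, \Gm)$, and its cokernel is killed by $|\Gamma|$.
\end{itemize}
\end{thm}
\begin{proof}
i) Put $H := \Gt \rtimes N$. The projection $H \to N$ and the multiplication $H \to G$ induce
\[
 \M_N \xleftarrow{\ \pi\ } \M_H \xrightarrow{\ p\ } \M_G .
\]
The fibre of $\pi$ over $F$ is $\M_{\Gt_F}$. The map $H \to G$ is surjective, and its kernel is isomorphic to $\Tt$. So the lifts of a $G$--torsor form a gerbe over $C$ banded by a twist of $\Tt$, which is again a Weil restriction of $\Gm$. Curves over algebraically closed fields have $H^2(-, \Gm) = 0$, so $p$ is surjective. It is smooth because coherent $H^2$ vanishes. Hence line bundles satisfy descent along $p$.

A point of $\M_H$ is a pair $(F, E)$ with $E \in \M_{\Gt_F}$. A point of $\M_H \times_{\M_G} \M_H$ is a triple $(F, E, \xi)$ with $\xi \in \M_{\Tt_F}$. Its second projection is $(\xi F, E^\xi)$, where $E^\xi$ corresponds to $E$ under $\M_{\Gt_F} \cong \M_{\Gt_{\xi F}}$.

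Apply Theorem \ref{thm:sc} over test schemes mapping to $\M_N$. It shows that each line bundle on $\M_H$ is canonically of the form $\ell(F) \otimes \calL_F(E)$, for a line bundle $\ell$ on $\M_N$ and a functorial family of reciprocity laws $\kappa_F$. A descent datum is an isomorphism
\[
 \ell(F) \otimes \calL_F(E) \longto \ell(\xi F) \otimes \calL_{\xi F}(E^\xi)
\]
that satisfies the cocycle condition. Its existence forces $\kappa$ to be invariant. By \eqref{shift} and Theorem \ref{thm:sc}(i), the isomorphism then comes from a unique $\rho_{\xi,F}$. The cocycle condition becomes the condition imposed on $\rho$. By Theorem \ref{thm:sc}(i) again, isomorphisms of descent data are isomorphisms of Cartan data.

iii) Let $G = G^0$. Then $p$ is a torsor under $\M_{\Tt}$. The fibres of $\pi$ are smooth and connected, so the components of $\M_H$ are the stacks $\M_H^\delta := \pi^{-1}(\M_T^\delta)$. The group $\pi_0(\M_{\Tt})$ permutes the components over $\M$ transitively. It permutes them freely, since $\alpha\alpha^\vee$ is an isogeny. So each $\M_H^\delta$ over $\M$ is a torsor under $\M_{\Tt}^0$. In particular $\Gamma(\M, \O_\M) = k$.

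Repeat the argument of (i) for this torsor. The stacks $(\M_{\Tt}^0)^n \times \M_T^\delta$ have only constant functions. So if $\partial \ell \cong \Theta_m$, there is a unique $\rho$ that is the identity for $\xi = 1$, and it satisfies the cocycle condition automatically. Therefore
\[
 \relPic(\M) = \{ (m, \ell) \in \Z^{\pi_0(C')} \times \relPic(\M_T^\delta) : \partial\ell = \Theta_m \}.
\]
By \eqref{torus}, this functor is representable. By Lemma \ref{class}, it maps to $\NS(G,\delta)$. On $J_T^\vee$ the map $\partial$ is $(\alpha^\vee)^t$, which gives the kernel.

Conversely, let $(m,w,\phi) \in \NS(G,\delta)$, and choose $\ell$ with invariants $(w,\phi)$. By Lemma \ref{class}, $\partial\ell \otimes \Theta_m^{-1}$ lies in $J_\Delta^\vee \times J_T^\vee$. It is trivial along $\xi = 1$, so it lies in $J_\Delta^\vee$. The map $\alpha^\vee: J_\Delta \to J_T$ has finite kernel, so its dual is surjective. We can thus change $\ell$ by a point of $J_T^\vee$ so that $\partial \ell = \Theta_m$. This proves (iii), and also (ii) for $G = G^0$.

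ii) and iv) After twisting $G$, we may assume that $\M$ contains the trivial torsor. The component of the trivial torsor in $\M_{G/G^0}$ is the classifying stack of the finite group $(G/G^0)(C)$. The fibre of $\M_G$ over its base point is $\M_{G^0}$. Hence $\M = [\M'/\Gamma]$, where $\M'$ is a component of $\M_{G^0}$ and $\Gamma$ is its stabiliser. So $\Gamma(\M, \O_\M) = k$.

An $S'$--point of $\relPic(\M')^\Gamma$ defines a central extension of $\Gamma$ by $\Gm$ over $S'$. Its preimages in $\relPic(\M)$ are the splittings of this extension, and these form an affine $S'$--scheme of finite type. This proves representability and gives the kernel. Finally, $\bigotimes_{\gamma \in \Gamma} \gamma^* \calL$ descends to $\M$ for every $\calL$, so $|\Gamma|$ kills the cokernel.
\end{proof}

\begin{example}
Let $G$ be constant and connected. Then $J_T^\vee = \relHom(X_*(T), J_C)$, and the kernel in (iii) is $\relHom(\pi_1(G), J_C)$. Definition \ref{def:NS} prescribes $w$ and $\phi$ on the coroot lattice in terms of an even Weyl invariant form, as in \cite[\S 5.2]{BH}. So (iii) is the sequence \eqref{BHseq}.
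\end{example}

\begin{example}
Let $G = \mathrm{PU}_3$ be the quasi-split group attached to a connected \'etale double cover $\Delta \to C$. Let $\sigma$ be the involution of the cover, and $P$ its Prym variety. Here $\alpha$ identifies $J_T$ with $J_\Delta$, and $\alpha^\vee = 2 - \sigma$. The equations determine $w$ and force $\phi = m\,\theta\,(2 + \sigma)/3$. This is a homomorphism if and only if $3 \mid m$ or $P = 0$. Hence
\[
 \relPic(\M) \cong P[3] \times \Z
\]
in every characteristic. A generator of the factor $\Z$ has central charge $3$ if $g_C \geq 2$, and central charge $1$ if $g_C = 1$.
\end{example}

\end{document}
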